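\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\KK}{\mathcal K}
\newcommand{\Ai}{\mathcal A}
\newcommand{\one}{\mathbf 1}

\begin{document}

\begin{center}
{\Large\bf Edge Universality for Non-Integrable Dynamics\\[4pt] on Gelfand-Tsetlin Patterns}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
In the push-block dynamics on Gelfand-Tsetlin patterns, a particle can never displace the particles that block it. We let each of them give way with a fixed probability $\alpha$. This destroys both the Gibbs property of the pattern and the autonomy of its edge. We prove that for every $\alpha<1/2$ the scaling limit at the edge is nevertheless unchanged. The outermost diagonal converges to the KPZ fixed point. From the packed initial condition it has Tracy-Widom fluctuations, and the diagonals converge jointly to the Airy line ensemble. With finitely many diagonals the same holds for every $\alpha<1$, and it fails at $\alpha=1$. The results allow the interaction to depend arbitrarily on the past, subject to a bound on its strength.
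\end{abstract}

\noindent{\bf Keywords:} Gelfand-Tsetlin pattern; KPZ universality; Airy line ensemble; directed landscape; last passage percolation.

\noindent{\bf AMS Subject Classification:} Primary 60K35; Secondary 82C22.

\section{Introduction}

In \cite{WW}, Warren and Windridge study particles on a Gelfand-Tsetlin pattern which jump independently, except that each row blocks and pushes the next. They show that, for suitable initial laws, every row is a system of random walks conditioned not to collide. The same was found independently by Borodin and Ferrari \cite{BF}, and earlier by Warren \cite{W} for Brownian particles. The edges of the pattern are particle systems with purely local interactions, so these dynamics explain why such systems have the Tracy-Widom fluctuations of a random matrix.

The explanation is fragile. It needs a strict order of priority, under which a particle never moves one that blocks it. If this order is relaxed, the intertwining behind the result fails, and the edge is driven by the whole interior of the pattern. One would like to know whether the conclusion survives, since the interest of the Tracy-Widom law lies in its expected universality.

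We show that it does. Suppose that each particle in the way of a jump gives way with probability $\alpha$. At $\alpha=0$ this is the Poisson model of \cite{WW}, and at $\alpha=1$ it is a three-dimensional last passage percolation. For every fixed $\alpha<1/2$ we find the joint space-time limit of the diagonals at the right hand edge, and prove that it does not depend on $\alpha$.

The limiting objects are the Airy line ensemble \cite{PS,CH}, the KPZ fixed point \cite{MQR} and the directed landscape \cite{DOV}. Convergence to them is known for the solvable last passage models \cite{DNV,DV}, and we rely on this. Beyond the determinantal setting, the Airy line ensemble has been reached through a Gibbs property \cite{AH}, for conditioned random walks \cite{DFW}, and for diffusions of Dyson type \cite{HXX}. Convergence of exclusion processes to the KPZ fixed point is treated in \cite{QS,ACH}, using their explicit invariant measures or their algebraic structure. Universality of push-block dynamics with a fixed number of rows is due to Gorin and Shkolnikov \cite{GS}. For $\alpha>0$ we have no Gibbs property, invariant measure or exact formula to work with, and the perturbation does not weaken as the scale grows. We know of no earlier Tracy-Widom limit for a two-dimensional growth model in this situation.

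The proof compares the two effects of a collision between neighbouring diagonals. The outer one is sometimes pushed forward and the inner one is sometimes held back. In last passage percolation, a change at one site matters only if a future optimal path passes through that site. At a point of contact this is at least as likely for the inner diagonal as for the outer one, because the inner diagonal is lower elsewhere. This gives a supermartingale which bounds the total loss of every diagonal. We then show that, near \emph{every} point of contact, the two diagonals separate at many scales. It follows that the gain of the outer diagonal is a vanishing fraction of the loss of the inner one.

The identity in Lemma \ref{l:burke} is a form of Burke's theorem, which is used in this context in \cite{OY}; for related exponential identities see \cite{R,EJS}. The covering argument for exceptional points follows the pattern of Orey and Taylor \cite{OT}, and Appendix \ref{a:walk} is in the spirit of Wiener's test.

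\section{Description of dynamics and results}

\subsection{Imperfect blocking}

Let $(x^m_i)_{1\le i\le m}$ be an infinite pattern of non-negative integers with $x^{m+1}_i\le x^m_i\le x^{m+1}_{i+1}$. We read it along the diagonals parallel to its right hand edge, writing $X_j(n)=x^{n+j-1}_n$ for the particle of \emph{diagonal} $j$ at \emph{level} $n\ge1$. The interlacing conditions become
\[
X_{j+1}(n)\le X_j(n)\le X_j(n+1).
\]
We keep the first $k$ diagonals, where $k=\infty$ gives the whole pattern.

Each particle $(j,n)$ has an independent Poisson clock of rate one. Each ring carries an independent \emph{strength} $\sigma$, with $\PP(\sigma\ge\ell)=\alpha^\ell$ for $\ell\ge0$. The \emph{blockers} of $(j,n)$ are the particles $(i,n)$ with $i<j$ and $X_i(n)=X_j(n)$. A jump of $(j,n)$ moves it one step and pushes whatever is in its way:
\[
X_i(m)\mapsto X_i(m)\vee\big(X_j(n)+1\big),\qquad i\le j,\ m\ge n .
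\]
Suppose the clock of a particle with $\ell$ blockers rings. The jump is made if $\ell=0$ and is suppressed if $\ell>\sigma$. If $1\le\ell\le\sigma$, either outcome is allowed.

An \emph{$\alpha$-process} is any process $X_j(n,T)$ which evolves in this way and is adapted to a filtration $(\FF_T)$ in which the marked clocks are Poisson processes. The main example always jumps when $\ell\le\sigma$, which means that each blocker gives way independently with probability $\alpha$. The $0$-process is that of \cite[Section 2.1]{WW} with unit rates.

There is no explosion when $k=\infty$ and $\alpha<1$. On the levels $n\le n_0$, all the diagonals after some index $J$ coincide, so a particle of diagonal $J+i$ has at least $i-1$ blockers. Hence the growth of $J$ is dominated by a compound Poisson process, and the total jump rate on these levels is at most $n_0(J+1/(1-\alpha))$.

In the main example with $\alpha>0$, the pattern is not uniformly distributed given one of its rows. To see this, start from zero and consider the three patterns with third row $(0,1,1)$. Two of them are reached in one jump and the third is not.

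Throughout the paper we assume that
\begin{equation}\label{e:alpha}
0\le\alpha<1/2,\qquad\text{or}\qquad 0\le\alpha<1\ \text{ and }\ k<\infty .
\end{equation}

A \emph{path} $\gamma$ from $(m,S)$ to $(n,T)$ occupies level $i$ during $[S_i,S_{i+1}]$, where $S=S_m\le\dots\le S_{n+1}=T$. Its weight $P_j(\gamma)$ is the sum over $i$ of the number of rings of $(j,i)$ in $(S_i,S_{i+1}]$. The largest weight is denoted by $P_j(m,S;n,T)$, and is $-\infty$ if there is no path. We add unused clocks at the levels $n\le0$, so that it is always defined.

For a non-decreasing sequence $H$, let $J_nH$ be obtained by replacing $H(m)$ with $H(m)\vee(H(n)+1)$ for $m\ge n$. The \emph{free motion} applies $J_n$ at every ring of $(j,n)$. If diagonal $j$ moved freely after time $S$, it would be at
\[
\Phi_{j,S}(n,T)=\max_m\big(X_j(m,S)+P_j(m,S;n,T)\big).
\]
Our first result says that the pushes increase the probability of reaching any given height by at most a constant factor.

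\begin{theorem}\label{t:compare}
There is a constant $C_*=C_*(\alpha,k)$ with the following property. If $Q$ is a countable set of points with times at least $S$, and $g$ is an $\FF_S$-measurable function on $Q$, then
\[
\PP(X_j>g\text{ somewhere on }Q\mid\FF_S)\le C_*\,\PP(\Phi_{j,S}>g\text{ somewhere on }Q\mid\FF_S).
\]
\end{theorem}

\subsection{The scaling limit}

Fix $b\in(0,1)$ and put $\mu=b/(1-b)$. We look in the direction $n\approx T/\mu^2$. For each large $N$, take an $\alpha$-process with a deterministic initial pattern, an integer $n_N\ge1$ and a real number $c_N$. A point $(x,t)$ stands for the time and level
\begin{equation}\label{e:coords}
T=b(1-b)N^3t,\qquad n=n_N+\Big\lfloor \frac{T}{\mu^2}+\frac{2N^2x}{\mu(1+\mu)}\Big\rfloor .
\end{equation}
If $p=(x,s)$ and $q=(y,t)$ stand for $(m,S)$ and $(n,T)$, set
\[
h^N_j(q)=\frac{X_j(n,T)-\mu n-T/b-c_N}{N},\qquad
\LL^N_j(p;q)=\frac{P_j(m,S;n,T)-\mu(n-m)-(T-S)/b}{N},
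\]
with $h^N_j(q)=-\infty$ if $n<1$. We assume that for some constant $C_0$,
\begin{equation}\label{e:initial}
h^N_1(x,0)\le C_0-|x|/C_0,\qquad h^N_j(\cdot,0)\to f_j\not\equiv-\infty\quad\text{for each }j .
\end{equation}
The convergence is that of hypographs: $\limsup h^N_j(x_N,0)\le f_j(x)$ whenever $x_N\to x$, and $h^N_j(x_N,0)\to f_j(x)$ for some such sequence. In particular $f_j$ is upper semicontinuous.

Let $\LL_1,\LL_2,\dots$ be independent directed landscapes. A \emph{curve} is a continuous family of points $\gamma_r$, $0\le r\le t$, where $\gamma_r$ has time coordinate $r$. Its length is defined as in \cite{DOV} by
\[
|\gamma|^j_{r,t}=\inf\Big\{\sum_i\LL_j(\gamma_{r_{i-1}};\gamma_{r_i}):\ r=r_0<\dots<r_m=t\Big\}.
\]
Put $h_0=+\infty$ and define, for $q=(y,t)$ with $t>0$,
\begin{equation}\label{e:limit}
h_j(q)=\sup_{\gamma:\,\gamma_t=q}\ \min\Big\{f_j(\gamma_0)+|\gamma|^j_{0,t},\ \inf_{0<r\le t}\big(h_{j-1}(\gamma_r)+|\gamma|^j_{r,t}\big)\Big\}.
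\end{equation}
This is Skorokhod reflection below $h_{j-1}$, carried out along each curve and then optimised over curves. The following is the main result of the paper.

\begin{theorem}\label{t:main}
Assume \eqref{e:alpha} and \eqref{e:initial}. Then $(\LL^N_j,h^N_j)_j$ converges in distribution to $(\LL_j,h_j)_j$, uniformly on compact subsets of $\{s<t\}$ and of $\R\times(0,\infty)$ respectively. In particular the first diagonal converges to
\[
h_1(q)=\max_x\big(f_1(x)+\LL_1(x,0;q)\big),
\]
the KPZ fixed point started from $f_1$.
\end{theorem}

For this description of the KPZ fixed point see \cite{NQR}. Note that $h_j$ does not depend on the landscapes with larger index. The order of priority, which is absent from the particle system, reappears in the limit.

The case $\alpha=0$ follows from \cite{DV,DNV} by the soft arguments of Sections \ref{s:I} and \ref{s:IV}, and the substance of the theorem is the case $\alpha>0$. The decay in \eqref{e:initial} is needed for our test function, so flat initial data are not covered.

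\subsection{The packed initial condition}

Let $(\Ai_j)_{j\ge1}$ be the parabolic Airy line ensemble.

\begin{theorem}\label{t:airy}
Assume \eqref{e:alpha}, start from the zero pattern, and take $n_N=1$, $c_N=0$. Then $(h^N_j(\cdot,1))_j$ converges in distribution to $(\Ai_j)_j$, uniformly on compact sets. In particular, if $n=\lfloor T/\mu^2\rfloor$ and $T\to\infty$, then
\[
\frac{X_1(n,T)-T-2\sqrt{nT}}{(T/n)^{1/6}\,(\sqrt T+\sqrt n)^{2/3}}
\]
converges to the GUE Tracy-Widom distribution.
\end{theorem}

For $2\le k<\infty$ the range of $\alpha$ is optimal. If every jump is made, then $X_1$ dominates the maximum of two independent free motions, and the conclusion is false. For $k=\infty$ we do not know the optimal threshold.

\subsection{Results used from elsewhere}\label{s:inputs}

We use three facts about the integrable case. Throughout, $\eta=1/24$, and $d(p,q)=(y-x)^2/(t-s)$ for $p=(x,s)$, $q=(y,t)$. We fix a time horizon and work below it.

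\emph{(a) Convergence of passage values.} Each $\LL^N_j$ converges in distribution to the directed landscape, uniformly on compact subsets of $\{s<t\}$. This is the Poisson lines case of \cite[Theorems 1.7, 1.8 and Section 13]{DV}. There the spatial variable is measured along a level. Passing to \eqref{e:coords} reflects space and changes the rescaled times by $O(1/N)$, which does not affect the statement.

\emph{(b) Bounds on the landscape.} The landscape is continuous and satisfies $\LL(p;q)\ge\LL(p;p')+\LL(p';q)$. Its law is invariant under translations and under $1{:}2{:}3$ scaling. By \cite[Corollary 10.7]{DOV},
\begin{equation}\label{e:dov}
|\LL_j(p;q)+d(p,q)|\le\Theta_j\,(t-s)^{1/4}(1+|x|+|y|)^\eta
\end{equation}
for all $p,q$, where $\Theta_j$ has moments of all orders.

A \emph{slab of scale $r$} is a time interval of length at most $r^3$, together with an abscissa $x_*$. For such a slab put
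\[
\rho(p,q)=r\big(1+(|x-x_*|+|y-x_*|)/r^2\big)^\eta .
\]
Let $V_j$ be the least number, at least $1$, such that $|\LL_i+d|\le V_j\rho$ for all $i\le j$ and all pairs of points in the slab. By scaling, each moment of $V_j$ is bounded uniformly over slabs.

\emph{(c) Conditioned Poisson walks.} Let $Z$ be the $0$-process started from zero. By \cite[Theorem 2.1]{WW}, its $n$th row $(Z_j(n-j+1,\cdot))_{j\le n}$ consists of $n$ Poisson walks conditioned to stay ordered. Let $n,T_0\to\infty$ with $T_0/n\to\mu^2$, and put $\chi=(T_0/n)^{1/6}(\sqrt{T_0}+\sqrt n)^{2/3}$ and $T=T_0+2b\chi^2y$. By \cite[Corollaries 1.4 and 1.6]{DNV},
\begin{equation}\label{e:dnv}
\chi^{-1}\Big(Z_j(n-j+1,T)-T-\sqrt{nT_0}-T\sqrt{n/T_0}\Big)\Rightarrow\Ai_j(y),
\end{equation}
jointly in $j$ and locally uniformly in $y$. The law of $\Ai_j(0)$ is unbounded above, since the Airy kernel has infinite rank on every half-line.

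\medskip

Whenever some of our random objects converge in distribution, we use Skorokhod's theorem to make them converge almost surely, and sample the rest of the $N$th system conditionally on them. Set $\LL_j(p;p)=d(p,p)=0$, and $\LL_j(p;q)=-\infty$ for distinct points with equal times. Then, also when $s=t$,
\begin{equation}\label{e:usc}
\limsup\LL^N_j(p_N;q_N)\le\LL_j(p;q)\qquad\text{whenever }p_N\to p,\ q_N\to q .
\end{equation}
Indeed, $\LL^N_j(p_N;q_N)\le\LL^N_j(p_N;q')-\LL^N_j(q_N;q')$ for $q'=(y,t+\varepsilon)$. We let $N\to\infty$, and then $\varepsilon\to0$ using \eqref{e:dov}.

\section{Proof of Theorem \ref{t:compare}}

\subsection{A weighted sum over diagonals}

Call $f$ a \emph{test function} if
\[
f(H)=\E\,\varphi\big(\sup_n(H(n)-G(n))\big)
\]
for some random sequence $G$ and some random non-decreasing function $\varphi\ge0$. For any sequence $g$,
\[
f(H\vee g)-f(H)=\E\big[\varphi(\sup(g-G))-\varphi(\sup(H-G))\big]_+ .
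\]
Therefore
\begin{equation}\label{e:submod}
f(H\vee g)-f(H)\le f(H'\vee g)-f(H')\qquad\text{if }H\ge H'.
\end{equation}
Write $\nabla_nf(H)=f(J_nH)-f(H)$. We have $J_nH=H\vee g$, where $g$ equals $H(n)+1$ on $[n,\infty)$ and $-\infty$ elsewhere. Hence
\begin{equation}\label{e:contact}
\nabla_nf(H)\le\nabla_nf(H')\qquad\text{if }H\ge H'\text{ and }H(n)=H'(n).
\end{equation}
By \eqref{e:alpha} we can choose $\kappa>0$ such that
\[
\vartheta:=\alpha(1+1/\kappa)<1,\qquad C_*:=\sum_{0\le i<k}\kappa^i<\infty .
\]

\begin{lemma}\label{l:weighted}
Let $f$ be a test function and let $i\ge j$. The rings of $(i,n)$ increase $\sum_{l\ge j}\kappa^{l-j}f(X_l)$ at a mean rate of at most $\kappa^{i-j}\nabla_nf(X_i)$. If $(i,n)$ has a blocker, the rate is at most $\vartheta$ times this.
\end{lemma}

\begin{proof}
Suppose there are $\ell$ blockers. The jump occurs at rate at most $\alpha^\ell$. It applies $J_n$ to the diagonals $i-\ell,\dots,i$ and leaves the others unchanged. By \eqref{e:contact}, the rate of increase is at most $\kappa^{i-j}\nabla_nf(X_i)$ multiplied by
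\[
\alpha^\ell(1+\kappa^{-1}+\dots+\kappa^{-\ell})\le\vartheta^\ell.\qedhere
\]
\end{proof}

To prove Theorem \ref{t:compare} we may assume that $Q$ is finite and, by conditioning, that $g$ is deterministic. Let $f_T(H)$ be the probability that the free motion started from $H$ at time $T$ exceeds $g$ at a point of $Q$ with time at least $T$. This is a test function, with $\varphi=\one_{(0,\infty)}$ and $G(n)=\min_{q\in Q}(g(q)-P_j(n,T;q))$.

Between the times of $Q$ it satisfies the backward equation $\partial_Tf_T+\sum_n\nabla_nf_T=0$, and just after those times it can only jump downwards. Rings of the diagonals $i<j$ do not move the diagonals $l\ge j$. So by Lemma \ref{l:weighted},
\[
\sum_{l\ge j}\kappa^{l-j}f_T\big(X_l(\cdot,T)\big)
\]
is a bounded non-negative supermartingale. At time $S$ it is at most $C_*f_S(X_j(\cdot,S))$, and it is at least $1$ when $X_j$ exceeds $g$ on $Q$. The theorem follows by optional stopping. \qed

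\subsection{An explicit test function}

For the next section we need a test function whose increments can be computed. Put $\lambda=1/N$ and $b_\pm=be^{\pm\lambda/2}$. Let $G(1)=0$, and let the increments $\xi_n=G(n+1)-G(n)$ be independent with $\PP(\xi_n\ge i)=b_+^i$. Define
\[
F(H)=\E\exp\big(\lambda\sup_n(H(n)-G(n))\big),\qquad\nu=(e^\lambda-1)/b_+ .
\]
Let $E_n^-$ and $E^+_n$ be the events that $H(m)-G(m)\le H(n)-G(n)$ for all $m<n$ and for all $m>n$ respectively.

\begin{lemma}\label{l:burke}
If $F(H)<\infty$, then $\sum_n\nabla_nF(H)=\nu F(H)$, and
\begin{equation}\label{e:grad}
\nabla_nF(H)=(e^\lambda-1)\,e^{\lambda H(n)}\,\E\big[e^{-\lambda G(n)};E_n^-\big]\,\PP(E^+_n).
\end{equation}
\end{lemma}

\begin{proof}
We have $F(H)\ge e^{\lambda H(n)}(\E e^{-\lambda\xi_1})^{n-1}$. By the strict form of Jensen's inequality and the law of large numbers, $H(n)-G(n)\to-\infty$. Since $G$ is non-decreasing, $J_n$ raises the maximum of $H-G$ by one if $n$ is a maximiser, and leaves it unchanged otherwise. This gives \eqref{e:grad}.

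The event $E_n^+$ has the form $\{\xi_n\ge\zeta\}$, where $\zeta\ge0$ is independent of $\xi_n$. The same event with strict inequalities is $\{\xi_n\ge\zeta+1\}$, which has probability $b_+\PP(E_n^+)$. Decomposing $F(H)$ according to the last maximiser gives the sum.
\end{proof}

We now express $F$ in rescaled variables. Let $x$ stand for the level $n$ at time $T$. Weighting by $e^{-\lambda G(n)}$ changes the parameter of $\xi_1,\dots,\xi_{n-1}$ to $b_-$. Under this new law put
\[
B^N_x(y)=\big(G(m)-G(n)-\mu(m-n)\big)/N,
\]
where $y$ stands for the level $m$. As $y$ moves away from $x$ in either direction, this is a random walk with drift $1+o(1)$ and variance $2+o(1)$ per unit length.

We have $\nu=\lambda/b+O(\lambda^3)$ and $\log\E e^{-\lambda\xi_1}=\log\frac{1-b_+}{1-b_-}=-\lambda\mu+O(\lambda^3)$. So there are constants $A_N$ such that, if $h$ is $H$ rescaled in the same way as $X_j(\cdot,T)$,
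\begin{equation}\label{e:tilt}
\hat F_T(H):=A_Ne^{-\nu T}F(H)=e^{O(1+|x|/N)}\ \E\exp\sup_y\big(h(y)-B^N_x(y)\big).
\end{equation}
The prefactor does not depend on $H$.

For fixed $\varepsilon<1/C_0$ and large $N$, the process $\exp(-(1+\varepsilon)(B_0^N(y)+|y|/C_0))$ is a supermartingale in $|y|$ on each side of the origin. Hence \eqref{e:initial} and \eqref{e:tilt} show that $\hat F_0(X_1(\cdot,0))$ is bounded in $N$.

A \emph{push} of diagonal $j$ at level $n$ is a move of that diagonal caused by a ring of $(i,n)$ with $i>j$. It can occur only at a \emph{contact point}, where $X_j(n)=X_{j+1}(n)$, and its rate there is at most $\alpha/(1-\alpha)$. Let
\[
\bar X_j(q)=\max_p\big(X_j(p)+P_j(p;q)\big),
\]
the maximum being over all levels and times, and let $\bar h^N_j$ be its rescaled version. The process $\bar X_j$ dominates $X_j$. It follows the free motion, except that at each push it is replaced by its maximum with the new value of $X_j$.

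\begin{lemma}\label{l:apriori}
There is a constant $C$, which may depend on $j$ but not on $N$, such that
\begin{equation}\label{e:loss}
\E\int_0^\infty\sum_n\nabla_n\hat F_T(X_{j+1})\,\one_{[X_j(n)=X_{j+1}(n)]}\,dT\le C\qquad(j<k).
\end{equation}
Moreover, for large $N$ there are random variables $\Xi^N_j\ge0$ with $\PP(\Xi^N_j>u)\le Ce^{-u}$ and
\begin{equation}\label{e:global}
h^N_j(x,t)\le\bar h^N_j(x,t)\le\Xi^N_j+|x|/2\qquad\text{for all }x,t.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{e:submod}, a push at level $n$ increases $F(\bar X_j)$ by at most $\nabla_nF(X_j)$. Hence $F(\bar X_j)$ grows at a mean rate of at most $\nu/(1-\alpha)$ times its value. The same holds with the supremum in $F$ restricted to $n\le n_0$, in which case the sum in Lemma \ref{l:burke} is at most $\nu F$. Gronwall's inequality and monotone convergence show that $F(\bar X_j)$ is integrable.

By Lemmas \ref{l:weighted} and \ref{l:burke}, the non-negative process $\sum_l\kappa^{l-1}\hat F_T(X_l)$ has drift at most $-(1-\vartheta)\kappa^j$ times the integrand in \eqref{e:loss}. Its initial value is bounded, so \eqref{e:loss} follows.

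The process $\hat F_T(\bar X_j)$ is a submartingale whose drift comes only from pushes. By \eqref{e:contact} and \eqref{e:loss}, its mean is bounded. Now apply Doob's inequality, and use \eqref{e:tilt} with $y=x$ in the supremum.
\end{proof}

\section{Proof of Theorem \ref{t:main}}

We first construct subsequential limits. We then show that neighbouring diagonals separate near every point of contact, and deduce that the pushes have no effect in the limit. Finally we identify the limit.

\subsection{Part I: Subsequential limits}\label{s:I}

Let $Z^p$ be the $0$-process started from zero at $p=(m,S)$, on the levels $n\ge m$. For a point $p'$ of a path $\gamma$, let $\gamma^{p'}$ be the part of $\gamma$ after $p'$. Put $X_0=+\infty$.

\begin{lemma}\label{l:path}
For every path $\gamma$ from $p$ to $q$,
\begin{equation}\label{e:path}
X_j(q)\ge\min\Big\{X_j(p)+P_j(\gamma),\ \min_{p'\in\gamma}\big(X_{j-1}(p')+P_j(\gamma^{p'})\big)\Big\}.
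\end{equation}
For $X=Z^p$, some path gives equality. Consequently $X_j(q)\ge X_j(p)+Z^p_j(q)$, and this remains true if some of the rings are withheld from $Z^p$.
\end{lemma}

\begin{proof}
The value of $X_j$ is non-decreasing along $\gamma$, and increases at each ring on $\gamma$ whose jump is made. At the last ring whose jump is suppressed, if there is one, $X_j=X_{j-1}$. This proves \eqref{e:path}.

If $Z^p_j(q)=v>0$, this value was created by a jump in diagonal $j$ from $v-1$ to $v$, at a level and time no greater than those of $q$. Tracing such jumps backwards gives a path from $p$ with $P_j(\gamma^{p'})\ge Z^p_j(q)-Z^p_j(p')$ for all $p'\in\gamma$. Since $Z^p_j\le Z^p_{j-1}$, this path gives equality. The last claim follows by induction on $j$, using this path in \eqref{e:path}.
\end{proof}

Pass to a subsequence along which $(\LL^N_j,\Xi^N_j)_j$ converges to $(\LL_j,\Xi_j)_j$. Let $\KK\subset\R\times(0,\infty)$ be compact and let $R$ be large. If $p=(x,s)$ has $|x|>R$, a maximising path from $p$ to $q\in\KK$ passes through a point $p'$ with abscissa $\pm R+o(1)$. Then $h_j^N(p)+\LL^N_j(p;q)\le\bar h^N_j(p')+\LL^N_j(p';q)$. By \eqref{e:dov}, \eqref{e:usc} and \eqref{e:global},
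\begin{equation}\label{e:local}
\limsup_N\ \sup_{|x|>R,\ q\in\KK}\big(h^N_j(p)+\LL^N_j(p;q)\big)\le\Xi_j+R/2+C\Theta_jR^\eta-R^2/C ,
\end{equation}
where $C$ depends only on $\KK$.

In the rest of this section $h_j$ denotes a subsequential limit, and we must show that it satisfies \eqref{e:limit}. We put $h_j(\cdot,0)=f_j$ and
\[
\phi_{j,s}(q)=\max_x\big(h_j(x,s)+\LL_j(x,s;q)\big).
\]
We write $\FF_s$ for the $\sigma$-field generated by all the $h_j$ and $\LL_j$ up to time $s$. The landscapes after time $s$ are independent of $\FF_s$, since this property passes to the limit.

\begin{proposition}\label{p:limits}
Along a further subsequence, the $h^N_j$ converge jointly with $(\LL^N_j,\Xi^N_j)_j$, locally uniformly on $\R\times(0,\infty)$, to continuous functions $h_1\ge h_2\ge\dots$ with the following properties.
\begin{enumerate}
\item[(i)] For all $p,q$ with $0<s<t$, there is a point $p'$ with time in $[s,t]$ such that $\LL_j(p;p')+\LL_j(p';q)\ge\LL_j(p;q)$ and
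\[
h_j(q)\ge\LL_j(p;q)+\min\big\{h_j(p),\ h_{j-1}(p')-\LL_j(p;p')\big\}.
\]
\item[(ii)] In each slab, for all $p,q$ with $0\le s<t$, and with $C$ depending only on $j$,
\[
h_j(q)\ge h_j(p)-d(p,q)-CV_j^C\rho(p,q).
\]
\item[(iii)] If $s\ge0$, $Q$ is a countable set of points with times greater than $s$, and $g$ is $\FF_s$-measurable, then
\[
\PP(h_j>g\text{ somewhere on }Q\mid\FF_s)\le C_*\,\PP(\phi_{j,s}\ge g\text{ somewhere on }Q\mid\FF_s).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $j$ and a diagonal argument. Suppose the statement holds for the diagonals before $j$.

\emph{Lower bounds.} Let $p_N\to p$ and $q_N\to q$, with $0<s<t$. Apply \eqref{e:path} to a maximising path from $p_N$ to $q_N$. By \eqref{e:dov} and \eqref{e:usc}, these paths stay in a bounded set. So along a subsequence the minimising points in \eqref{e:path} converge to some $p'$. By \eqref{e:usc} again, $\LL_j(p;p')+\LL_j(p';q)\ge\LL_j(p;q)$ and
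\begin{equation}\label{e:iN}
h^N_j(q_N)\ge\LL_j(p;q)+\min\big\{h^N_j(p_N),\ h_{j-1}(p')-\LL_j(p;p')\big\}-o(1).
\end{equation}

Suppose that $p,q$ lie in a slab, and choose units in which $r=1$ and $x_*=0$. Let $D$ be the horizontal distance from $p'$ to the segment $pq$. Then $d(p,p')+d(p',q)\ge d(p,q)+D^2$. Hence $D^2\le CV_j(1+|x|+|y|+D)^\eta$, and so $\rho(p,p')\le CV_j\rho(p,q)$. By (ii) for $j-1$,
\[
h_{j-1}(p')-\LL_j(p;p')\ge h_{j-1}(p)-CV_j^C\rho(p,q).
\]
Since $h_{j-1}(p)\ge h^N_j(p_N)-o(1)$, we obtain
\begin{equation}\label{e:iiN}
h^N_j(q_N)\ge h^N_j(p_N)-d(p,q)-CV_j^C\rho(p,q)-o(1).
\end{equation}

Next, fix $x$ with $f_j(x)>-\infty$, and take $x_N\to x$ with $h^N_j(x_N,0)\to f_j(x)$. By Lemma \ref{l:path} and \eqref{e:dnv}, $h^N_j(x,s)$ is bounded below by a variable which converges in law to
\begin{equation}\label{e:start}
f_j(x)+s^{1/3}\Ai_j(0).
\end{equation}
Together with \eqref{e:iiN} and \eqref{e:global}, this shows that $\sup_\KK|h^N_j|$ is tight.

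\emph{Equicontinuity.} Let $r$ be small and $s\in r^3\Z$. For $q=(y,t)$ near $\KK$ with $r^3<t-s<3r^3$, put
\[
g_s(q)=(-1/r)\vee\Big(r^{1/2}+\max_{|x|\le1/r}\big(h^N_j(x,s)-d((x,s),q)\big)\Big).
\]
Consider the event that the rescaled free motion from time $s$ exceeds $g_s$ at some such $q$. By \eqref{e:local} with $R=1/r$, and the moment bounds on $\Xi_j$, $\Theta_j$ and $V_j$, its limiting probability is smaller than any power of $r$. By Theorem \ref{t:compare}, the same is true with $h^N_j$ in place of the free motion. Here a countable set of points $q$ suffices, by right-continuity. Likewise, outside an event of such probability, the error term in \eqref{e:iiN} is at most $r^{1/2}$ for these pairs of points.

There are $O(r^{-3})$ values of $s$. So the following holds with probability tending to one as $N\to\infty$ and then $r\to0$. For each $q\in\KK$ there is a point $p=(x,s)$, with $|x|\le1/r$ and $\frac32r^3\le t-s\le\frac52r^3$, such that
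\[
h^N_j(q)\le h^N_j(p)-d(p,q)+2r^{1/2},\qquad h^N_j(q')\ge h^N_j(p)-d(p,q')-2r^{1/2}
\]
for all $q'$ within distance $r^3/2$ of $q$. Hence $h^N_j(q')\ge h^N_j(q)-5r^{1/2}$ whenever $|q-q'|$ is less than a number depending only on $r$. This gives tightness, with continuous limits.

\emph{The three properties.} Now \eqref{e:iN} gives (i), and \eqref{e:iiN} gives (ii) for $s>0$. By \eqref{e:start}, almost surely $\limsup_{s\to0}h_j(x,s)\ge f_j(x)$ for each fixed $x$. Applying this on a countable dense subset of the graph of $f_j$ extends (ii) to $s=0$.

By \eqref{e:local}, the rescaled free motion from time $s$ converges to $\phi_{j,s}$. For finite $Q$ and deterministic $g$, multiply the inequality of Theorem \ref{t:compare} by a bounded non-negative continuous function of the past, and let $N\to\infty$. This gives (iii) in that case. Regular conditional distributions and monotone limits give the general case.
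\end{proof}

\subsection{Part II: Neighbouring diagonals separate}

Fix $j<k$. The next lemma says that two diagonals are very unlikely to be close along a long interval.

\begin{lemma}\label{l:sep}
There are $w_0$ and $\pi_0>0$ with the following property. Let $w\ge w_0$ and $\varrho>0$, and let $0<s<t$ satisfy $\varrho^3/2\le t-s\le\varrho^3$. Let $I$ be a compact interval of length at least $6Mw\varrho^2$, where $M$ is an integer. Let $E$ be the event that the oscillation of $h_j$ on $I\times[s,t]$ is less than $w\varrho$, and that $h_j-h_{j+1}<\varrho$ on $I\times\{t\}$. Then
\[
\PP(E\mid\FF_s)\le(1-\pi_0)^M .
\]
\end{lemma}

\begin{proof}
The event is open, so it suffices to prove the bound for $h^N$ with $N$ large. Replacing $N$ by $\varrho N$, we may take $\varrho=1$. Condition on the past up to time $s$. We may assume that $h^N_j(\cdot,s)$ oscillates by less than $w$ on $I$.

Divide $I$ into $M$ equal intervals with centres $z_i$. Let $y_i$ maximise $h^N_j(y,s)-|y-z_i|$ over the lattice points of $I$, and put $p_i=(y_i,s)$ and $q_i=(y_i,t)$. Then $|y_i-z_i|\le w+o(1)$, so the rectangles $D_i=[y_i-w,y_i+w]\times[s,t]$ are disjoint. On $E$,
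\begin{equation}\label{e:cone}
h^N_{j+1}(p)\le h^N_j(p)\le h^N_j(p_i)+|x-y_i|+1
\end{equation}
for every point $p$, with abscissa $x$, on the bottom or the sides of $D_i$. We shall bound $h^N_{j+1}(q_i)$ from above and $h^N_j(q_i)$ from below, using only the rings in $D_i$.

\emph{The inner diagonals.} The largest permitted outcome of a ring of $(l,n)$ with strength $\sigma$ is
\[
X_{l'}(m)\mapsto X_{l'}(m)\vee\min\big\{X_l(n)+1,\ X_{l-\sigma-1}(n)\big\},\qquad l'\le l,\ m\ge n,
\]
where diagonals with non-positive index equal $+\infty$. This map preserves order. Let $\beta(p)$ be the largest unscaled height allowed by \eqref{e:cone}.

Define a process $(Y_l)_{l>j}$ as follows. It starts from $-\infty$. It makes the update above at the rings in $D_i$ of the diagonals $l>j$, with $Y_l=+\infty$ for $l\le j$. In addition, at the time of each point $p$ on the bottom or the sides of $D_i$, every $Y_l$ is raised to at least $\beta(p)$ at all levels from that of $p$ upwards. Rings outside $D_i$ affect $X$ inside it only through the sides. So on $E$ we have $X_l\le Y_l$ in $D_i$ for all $l>j$.

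The proof of Theorem \ref{t:compare} applies to $Y$, if the free motion is given the same boundary values and is also confined to the rings in $D_i$. Indeed, Lemma \ref{l:weighted} concerns one clock at a time. The future boundary values are absorbed into the random function $\varphi$, so raising $Y$ on the boundary does not change the supermartingale. Hence the probability that the rescaled value of $Y_{j+1}(q_i)$ exceeds $h^N_j(p_i)+\Lambda$ is at most
\[
C_*\,\PP\Big(\max_p\big(|x-y_i|+1+\LL^N_{j+1}(p;q_i)\big)>\Lambda\Big).
\]
By \eqref{e:dov} and \eqref{e:usc} we can fix $\Lambda>0$, independently of $w$, so that this is at most $1/2$ for large $N$.

\emph{The outer diagonals.} Let $\zeta_l$ be $Z^{p_i}_l$, centred and scaled in the same way as $\LL^N_l(p_i;\cdot)$. Let $\zeta^w_l$ be the same quantity when only the rings in $D_i$ are used. By Lemma \ref{l:path},
\[
h^N_j(q_i)\ge h^N_j(p_i)+\zeta^w_j(q_i).
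\]
By \eqref{e:dnv}, there is $\pi_0>0$ such that $\PP(\zeta_j(q_i)>\Lambda+2)\ge3\pi_0$ for large $N$.

We claim that for each $l$ and $R$ the following holds with probability tending to one, as $N\to\infty$ and then $w\to\infty$: we have $\zeta^w_l(q)\ge\zeta_l(q)$ at every point $q$ of $[y_i-R,y_i+R]\times[s,t]$ where $\zeta_l(q)\ge-R$.

To see this, take the path $\gamma$ which gives equality in \eqref{e:path} for $\zeta_l(q)$. Its rescaled weight is at least $-R$. By \eqref{e:dov} and \eqref{e:usc}, with high probability it stays within some fixed distance $R'$ of $y_i$. At its points $p'$ we then have
\[
\zeta_{l-1}(p')\ge\zeta_l(q)-\LL^N_l(p';q)\ge-R''
\]
with high probability, for some fixed $R''$. The claim follows by induction on $l$, on applying \eqref{e:path} to $\zeta^w$ along $\gamma$. Thus $\PP(\zeta^w_j(q_i)>\Lambda+2)\ge2\pi_0$ for $w\ge w_0$ and large $N$.

The two bounds use different clocks, and different rectangles use different rings. So, independently for each $i$ and with probability at least $\pi_0$, both bounds hold. On $E$ they would give $h^N_j(q_i)-h^N_{j+1}(q_i)>2$, which is impossible.
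\end{proof}

Let $q=(x,t)$ be a point with $h_j(q)=h_{j+1}(q)$. For $y\ge0$ put
\[
g(y)=h_j(x+y,t)-h_j(q),\qquad g'(y)=h_{j+1}(x+y,t)-h_j(q).
\]
Given $K\ge1$ and $0<\delta<1/8$, call $r$ a \emph{good scale} for $(g,g')$ if there is $z\in[r^2/2,3r^2]$ such that
\begin{equation}\label{e:good}
\begin{gathered}
g'(y)\le K(r+y/r)\quad\text{for all }y\ge0,\qquad |g(z)|\le Kr,\\
g'(y)\le g(z)-\delta r\quad\text{for }|y-z|\le\delta r^2 .
\end{gathered}
\end{equation}
The points of contact are exceptional, so we need a statement that holds at all points simultaneously.

\begin{proposition}\label{p:good}
For each compact $\KK\subset\R\times(0,\infty)$ there are $K$ and $\delta$ such that, almost surely, every $q\in\KK$ with $h_j(q)=h_{j+1}(q)$ has arbitrarily small good scales.
\end{proposition}

\begin{proof}
Fix a base point $(x_*,t_*)$ in a compact neighbourhood of $\KK$, and measure abscissae from $x_*$. Put
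\[
r_i=2^{-i}t_*^{1/3},\qquad t_i=t_*-r_i^3\qquad(i\ge0).
\]
Let $\rho_i$ be the function $\rho$ of the slab $[t_i,t_{i+1}]$, which has scale $r_i$. All constants below are uniform in the base point.

\emph{Most scales are regular.} Let $W_i\ge1$ be the least number such that both $h=h_j$ and $h=h_{j+1}$ satisfy the following two conditions. For all $p,q$ in the slab with $p$ earlier than $q$,
\begin{equation}\label{e:lo}
h(q)\ge h(p)-d(p,q)-W_i\rho_i(p,q).
\end{equation}
For every $q$ at time $t_{i+1}$ there is a point $p$ at time $t_i$ with
\begin{equation}\label{e:up}
h(q)\le h(p)-d(p,q)+W_i\rho_i(p,q).
\end{equation}
Apply Proposition \ref{p:limits}(iii) with the continuous threshold $\max_p(h(p)-d(p,q)+u\rho_i(p,q))$. It shows that \eqref{e:up} fails for the constant $u$ with conditional probability at most $C_*\PP(V_{j+1}\ge u)$. Combining this with (ii), each moment of $W_i$ given $\FF_{t_i}$ is bounded by a constant. Also, $W_i$ is $\FF_{t_{i+1}}$-measurable.

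Call $l$ \emph{regular} if $W_i\le K_02^{\eta|i-l|}$ for all $i$. The number of values of $l$ spoiled by the index $i$ is at most
\[
m_i=\one_{[W_i>K_0]}\big(1+2\eta^{-1}\log_2W_i\big).
\]
Choose $K_0$ so large that $\E(2^{60m_i}\mid\FF_{t_i})\le2$. Then $\PP(\sum_{i\le3m}m_i>m/4)\le2^{1-12m}$. An index $i>3m$ can spoil some $l<2m$ only if $W_i>2^{\eta(i-2m)}$, and these events have total probability $O(2^{-11m})$. So with probability $1-O(2^{-11m})$, at least three quarters of the integers $l\in[m,2m)$ are regular.

Let $l$ be large and regular, and put $u_n(y)=(2^{|n-l|}(1+|y|/r_n^2))^\eta$. By Lemma \ref{l:hopf}, for $h=h_j$ and $h=h_{j+1}$,
\begin{equation}\label{e:reg}
|h(y',t)-h(y,t_n)|\le K_1u_n(y)^4r_n
\end{equation}
whenever $n\ge l/3$, $|y|\le1$, $|y'-y|\le r_n^2$ and $t_n\le t\le t_*$. In particular, taking $n=l-1$ and $y=0$, the oscillation of $h$ on $[-4r_l^2,4r_l^2]\times[t_l,t_*]$ is less than $K_2r_l$ for some constant $K_2$.

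\emph{Most scales have a gap.} Let $a$ be a large integer. Let $E_l$ be the event of Lemma \ref{l:sep} with
\[
I=[r_l^2,2r_l^2],\qquad s=t_{l+a},\qquad t=t_{l+3a},\qquad\varrho=r_{l+a},\qquad w=K_22^a .
\]
We can take $M=\lfloor2^a/(6K_2)\rfloor$. Thus for large $a$ the conditional probability of $E_l$ is at most $2^{-100a}$.

Values of $l$ that are congruent modulo $2a$ use non-overlapping time intervals. If $E_l$ occurs for more than $m/4$ of the integers $l\in[m,2m)$, then it occurs for more than $m/(8a)$ of them in one congruence class. The probability of this is at most
\[
2a\cdot2^{\lceil m/(2a)\rceil}\cdot2^{-100m/8}=O(2^{-11m}).
\]

\emph{A regular scale with a gap is good.} With probability $1-O(2^{-11m})$ there is a regular $l\in[m,2m)$ for which $E_l$ fails. Write $r=r_l$ and $n=l+3a$. The oscillation condition in $E_l$ holds, so there is $z_0\in[r^2,2r^2]$ with
\[
h_j(z_0,t_n)-h_{j+1}(z_0,t_n)\ge2^{-a}r .
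\]
By \eqref{e:reg}, on the set $\{|y-z_0|\le r_n^2,\ t_n\le t\le t_*\}$ each of the two functions differs from its value at $(z_0,t_n)$ by at most $2K_12^{-3a/2}r$. We take $a$ so large that this is less than $2^{-a}r/4$.

Now let $q=(x,t)$ be a point of contact in the box
\begin{equation}\label{e:box}
|x|\le r_{2m+3a}^2,\qquad t_{2m+3a}\le t\le t_* .
\end{equation}
The second and third conditions of \eqref{e:good} hold with $z=z_0-x$, $\delta=2^{-6a}$ and $K\ge K_2$.

For the first condition, suppose that $|x+y|\le r^2_{\lceil l/3\rceil}$. Let $n'\le l$ be the largest index with $|x+y|\le r_{n'}^2$. Then \eqref{e:reg}, centred at abscissa $0$, gives
\[
g'(y)\le2K_1(r_{n'}/r)^{4\eta}r_{n'}\le2K_1r_{n'}^2/r\le8K_1(r+y/r).
\]
For larger $y$, the ratio $y/r$ is at least a constant times $r^{-1/3}$. The condition then follows from $h_{j+1}\le\Xi_{j+1}+|\cdot|/2$, once $m$ exceeds a random threshold that is uniform over $\KK$.

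Finally, $\KK$ is covered by $O(2^{10m})$ boxes of the form \eqref{e:box}. The Borel-Cantelli lemma completes the proof.
\end{proof}

\subsection{Part III: The pushes have no effect}

\begin{proposition}\label{p:sub}
Almost surely, $h_j(y,t)\le\phi_{j,s}(y,t)$ for all $j$, all $y$ and all $0<s<t$.
\end{proposition}

\begin{proof}
The last diagonal, if there is one, is never pushed, so assume $j<k$. By continuity we may fix $s$, $t$ and $y$. Let $S$ and $T$ be the unscaled times. Fix $R$ and put $\KK=[-R,R]\times[s,t]$.

We first show that, almost surely,
\begin{equation}\label{e:ratio}
\sup\ \frac{\nabla_nF(X_j)}{\nabla_nF(X_{j+1})}\longrightarrow0,
\end{equation}
where the supremum is over the contact points in $\KK$. By compactness it suffices to consider contact points $q_N=(x_N,t_N)$ which converge to some $q\in\KK$. Then $h_j(q)=h_{j+1}(q)$.

Let $g_N$ and $g'_N$ be the increments of $h^N_j$ and $h^N_{j+1}$ to the right of $q_N$, and let $B^N=B^N_{x_N}(x_N+\cdot)$. The event $E_n^-$ for $X_j$ is contained in the same event for $X_{j+1}$. So by \eqref{e:grad}, the ratio at $q_N$ is at most
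\[
\PP\big(B^N\ge g_N\text{ on }[0,\infty)\big)\big/\,\PP\big(B^N\ge g'_N\text{ on }[0,\infty)\big),
\]
where only $B^N$ is random. This tends to zero by Proposition \ref{p:good} and Lemma \ref{l:walk}, which proves \eqref{e:ratio}.

Let $U$ start from $X_j$ at time $S$ and follow the free motion with the clocks of diagonal $j$. In addition, when diagonal $j$ is pushed to height $v$ at level $n$, raise $U$ to at least $v$ on $[n,\infty)$. Let $U'$ be defined in the same way, but let it respond only to the pushes with abscissa outside $[-R,R]$. Then
\[
X_j\le U\le\bar X_j,\qquad U'\le U .
\]

Consider the non-negative process $\hat F(U)-\hat F(U')$, which starts from zero. By Lemma \ref{l:burke}, the free motion contributes no drift. By \eqref{e:submod}, a push outside $[-R,R]$ does not increase it, and a push inside increases it by at most $\nabla_n\hat F(X_j)$.

Stop when the ratio in \eqref{e:ratio} first exceeds $\varepsilon$ at a contact point in $\KK$. By \eqref{e:loss}, the stopped process has mean at most $\varepsilon C\alpha/(1-\alpha)$. By \eqref{e:ratio}, the probability of stopping before $T$ tends to zero. Since $\varepsilon$ is arbitrary,
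\begin{equation}\label{e:Delta}
\Delta_N:=\hat F_T(U(\cdot,T))-\hat F_T(U'(\cdot,T))\to0\quad\text{in probability.}
\end{equation}

Write $\phi=\phi_{j,s}(\cdot,t)$, and let $u_N$ and $u'_N$ be $U(\cdot,T)$ and $U'(\cdot,T)$ rescaled. Suppose that $h_j(y,t)>\phi(y)+2\varepsilon$ with positive probability, for some $\varepsilon>0$.

The value of $U'$ is the maximum of $X_j(p)+P_j(p;\cdot)$ over the points $p$ at time $S$ and the pushes outside $[-R,R]$. So by \eqref{e:local} we can choose $R$ so large that, with positive probability, we also have $u'_N\le\phi+o(1)$ on $[y-1,y+1]$. On this event, for large $N$,
\[
u_N(y)\ge\phi(y)+2\varepsilon,\qquad u'_N(x)\le\Xi_j+1+|x|/2\quad\text{for all }x .
\]
The function $\phi$ is continuous, and $B^N_y$ converges to a Brownian motion with drift $1$ away from $y$. Hence the probability, over $B^N_y$, that $\sup(u'_N-B^N_y)\le\phi(y)+\varepsilon$ is bounded away from zero. On the other hand, $\sup(u_N-B^N_y)$ is always at least $\phi(y)+2\varepsilon$, and at least $\sup(u'_N-B^N_y)$. By \eqref{e:tilt}, $\liminf\Delta_N>0$ with positive probability. This contradicts \eqref{e:Delta}.
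\end{proof}

\subsection{Part IV: Identification of the limit}\label{s:IV}

Fix $j$ and $q=(y,t)$. We prove the two inequalities in \eqref{e:limit}.

\emph{The lower bound.} Let $\gamma$ be a curve ending at $q$ for which the minimum in \eqref{e:limit} has a finite value $v$. Put $\psi(r)=v-|\gamma|^j_{r,t}$. Length is additive, so
\[
\psi(0)\le f_j(\gamma_0),\qquad\psi(r)\le h_{j-1}(\gamma_r),\qquad\psi(r')-\psi(r)\le\LL_j(\gamma_r;\gamma_{r'})\quad(r<r').
\]
For the slabs $[0,8^{-l}]$, the Borel-Cantelli lemma shows that $V_j^C\rho\to0$ uniformly over bounded abscissae. So by Proposition \ref{p:limits}(ii), for each $\varepsilon>0$ there is a small $s>0$ with
\[
h_j(\gamma_s)\ge f_j(\gamma_0)+\LL_j(\gamma_0;\gamma_s)-\varepsilon\ge\psi(s)-\varepsilon .
\]

Take a fine partition of $[s,t]$, and apply Proposition \ref{p:limits}(i) to consecutive points $\gamma_r$, $\gamma_{r'}$. By \eqref{e:dov}, as the mesh tends to zero the point $p'$ is uniformly close to $\gamma_r$, and $\LL_j(\gamma_r;p')\le o(1)$. Since $h_{j-1}$ is continuous,
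\[
h_j(\gamma_{r'})\ge\LL_j(\gamma_r;\gamma_{r'})+\min\big\{h_j(\gamma_r),\ h_{j-1}(\gamma_r)-\varepsilon\big\}.
\]
The inequality $h_j(\gamma_r)\ge\psi(r)-\varepsilon$ therefore propagates along the partition, and $h_j(q)\ge v-\varepsilon$.

\emph{The upper bound.} By Proposition \ref{p:limits}(iii) with $s=0$, and \eqref{e:dov}, there is a finite random $\Theta'$ such that for all $(y',t')$,
\[
h_j(y',t')\le\max_x\Big(f_j(x)-\frac{(y'-x)^2}{t'}+\Theta'\,t'^{1/4}(1+|x|+|y'|)^\eta\Big).
\]
Hence $h_j$ is upper semicontinuous at time zero.

Given a partition of $(0,t]$, use Proposition \ref{p:sub} to choose points at the partition times, working backwards from $q$, so that consecutive points satisfy
\begin{equation}\label{e:chain}
h_j(p')-h_j(p)\le\LL_j(p;p').
\end{equation}
By the reverse triangle inequality, \eqref{e:chain} then holds for any two of the points. Take $p'=q$ and use \eqref{e:dov} and \eqref{e:global}. This shows that the points, and the values of $h_j$ at them, are bounded independently of the partition. Then \eqref{e:chain} bounds $d(p,p')$ for any two of the points, so the chains are uniformly H\"older continuous with exponent $1/2$.

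As the mesh tends to zero, a subsequence of the chains converges to a curve $\gamma$. It satisfies \eqref{e:chain} for any two of its points, including $\gamma_0$ by upper semicontinuity. Hence $|\gamma|^j_{r,t}\ge h_j(q)-h_j(\gamma_r)$ for $0\le r\le t$. Since $h_j\le h_{j-1}$, the minimum in \eqref{e:limit} for this curve is at least $h_j(q)$.

Thus every subsequential limit is the same function \eqref{e:limit} of the landscapes, and the whole sequence converges. For $j=1$ the formula reduces to the one in Theorem \ref{t:main}, because any two points with distinct times are joined by a geodesic \cite{DOV}. \qed

\section{Proof of Theorem \ref{t:airy}}

The zero pattern satisfies \eqref{e:initial}, with every $f_j$ equal to $0$ at the origin and to $-\infty$ elsewhere. By Theorem \ref{t:main}, the limit does not depend on $\alpha$ or $k$. We may therefore identify it using the $0$-process $Z$ with $k=\infty$.

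In \eqref{e:dnv} take $T_0=b(1-b)N^3$ and $n=\lfloor T_0/\mu^2\rfloor$, so that $\chi/N\to1$. In the coordinates \eqref{e:coords}, the level $n-j+1$ and the time $T_0+2b\chi^2y$ correspond to the point $(-y,1)+o(1)$. The two centrings differ by $o(N)$. The convergence in Theorem \ref{t:main} is locally uniform in space and time, so the left side of \eqref{e:dnv} converges to $h_j(-y,1)$.

Hence $(h_j(-\,\cdot\,,1))_j$ is the parabolic Airy line ensemble, whose law is invariant under reflection. The last assertion is the case $j=1$, $y=0$. \qed

\appendix

\section{A lemma on approximate Hopf-Lax evolutions}

This deterministic lemma gives \eqref{e:reg}. We use the notation $r_i$, $t_i$, $\rho_i$ and $u_n(y)$ from the proof of Proposition \ref{p:good}.

\begin{lemma}\label{l:hopf}
Let $1/C_1\le t_*\le C_1$. Let $h$ be continuous on $\R\times(0,t_*]$, with $h(\cdot,0)\le C_1$ and $h(x^\circ,0)\ge-C_1$ for some $|x^\circ|\le C_1$. Suppose that \eqref{e:lo} and \eqref{e:up} hold for all $i\ge0$, with $W_i\le K_02^{\eta|i-l|}$. Then \eqref{e:reg} holds provided $l\ge l_0$, where $l_0$ and $K_1$ depend only on $K_0$ and $C_1$.
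\end{lemma}

\begin{proof}
The symbol $\lesssim$ hides constants depending on $K_0$ and $C_1$. Fix $n\ge1$ and $|y|\le2$, and write $u_i=u_i(y)$. Consecutive values of $u_i$ differ by a factor of at most $2^{1/8}$.

Starting from $x_{n+1}=y$, use \eqref{e:up} to choose abscissae $x_n,\dots,x_0$ at the times $t_n,\dots,t_0$. Put
\[
\tau_i=t_{i+1}-t_i=\tfrac78r_i^3,\qquad v_i=\frac{x_{i+1}-x_i}{\tau_i},\qquad\omega=1\vee\max_{i\le n}\frac{|v_i|r_i}{u_i}.
\]
We first show that $\omega\lesssim1$. Summing a geometric series gives $|x_i-y|\lesssim\omega u_ir_i^2$. At abscissae of this size, the error terms in the slabs $i-1$ and $i$ are $\lesssim\omega^\eta u_i^2r_i$.

Apply \eqref{e:lo} twice along the straight line from $(x_{i-1},t_{i-1})$ to $(x_{i+1},t_{i+1})$, and compare the result with the two instances of \eqref{e:up}. This gives
\[
\frac{\tau_{i-1}\tau_i}{\tau_{i-1}+\tau_i}\,(v_i-v_{i-1})^2\lesssim\omega^\eta u_i^2r_i .
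\]
Taking square roots and summing,
\[
|v_i-v_0|\lesssim\omega^{\eta/2}u_i/r_i .
\]
Since $\sum_{i\ge1}\tau_i=\tau_0/7$, it follows that $|x_1|\le\tau_0|v_0|/7+O(\omega^{\eta/2}u_0)$. In the first slab, compare \eqref{e:up} with \eqref{e:lo} started from $x^\circ$. This gives $\tau_0|v_0|\le|x_1|+O(\omega^{\eta/2}u_0)$. Hence $|v_0|\lesssim\omega^{\eta/2}u_0$. Altogether $\omega\lesssim\omega^{\eta/2}$, and so $\omega\lesssim1$.

In particular $|x_n-y|\lesssim u_nr_n^2$. Let $|y'|\le2$ and $|y'-y|\le r_n^2$. Compare \eqref{e:up} at $(y,t_{n+1})$ with \eqref{e:lo} from $(x_n,t_n)$ to $(y',t_{n+1})$, and then exchange $y$ and $y'$. We obtain
\begin{equation}\label{e:space}
|h(y',t_{n+1})-h(y,t_{n+1})|\lesssim u_n^2r_n .
\end{equation}

Now let $|y|\le3/2$ and $n\ge l/3$. For large $l$ we have $|x_n|\le2$. Join $y$ to $x_n$ by $O(u_n)$ steps of length at most $r_n^2$. Along the way $u_n(\cdot)\lesssim u_n^{1+\eta}$. So \eqref{e:space} at time $t_n$, together with \eqref{e:up}, gives
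\[
h(y,t_{n+1})\le h(y,t_n)+O(u_n^4r_n).
\]
By \eqref{e:lo}, for $t_n\le t\le t_{n+1}$,
\[
h(y,t_n)-O(u_nr_n)\le h(y,t)\le h(y,t_{n+1})+O(u_nr_n).
\]
Thus $h(y,\cdot)$ oscillates by $O(u_n^4r_n)$ on the $n$th slab. These bounds decrease by a factor of at least $\sqrt2$ from one slab to the next. Summing them and using \eqref{e:space} gives \eqref{e:reg}.
\end{proof}

\section{A lemma on conditioned random walks}\label{a:walk}

Let $B^N(y)$, $y\ge0$, be the rescaled geometric walk with parameter $b_+$, started from zero. Inequalities between functions are understood at the lattice points.

\begin{lemma}\label{l:walk}
Let $g_N\ge g'_N$ vanish at zero and converge locally uniformly to continuous functions $g\ge g'$, and suppose that $g'_N(y)\le C+y/2$. If $(g,g')$ has arbitrarily small good scales, for some fixed $K$ and $\delta$, then
\[
\PP(B^N\ge g_N\mid B^N\ge g'_N)\to0 .
\]
\end{lemma}

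\begin{proof}
The law of a geometric walk conditioned to stay above a barrier is stochastically increasing in the starting height, the barrier and the parameter. Indeed, over a finite time the weight of a path is proportional to the parameter raised to the final height, so this follows from Holley's inequality \cite{H}. It extends to infinite time whenever the conditioning events have positive probability, as they do below.

Let $r\le1$ be a good scale. For large $N$, the function $g'_N$ lies below the line $2K(r+y/r)$. It also lies below the barrier $\Gamma$ obtained by lowering this line to $g(z)-\delta r/2$ on $|y-z|\le\delta r^2$.

Consider a geometric walk with rescaled drift $3K/r$, started at height $3Kr$ at a time $y_0\le r^2/4$. By Donsker's theorem and Brownian scaling, for large $N$ it has probability at least $c=c(K,\delta)>0$ of staying above $\Gamma$ for ever and being below $g(z)-\delta r/4$ at time $z$. Here the excess drift $K/r$ controls the walk at large times. Conditioning on staying above $\Gamma$ only increases this probability, and it multiplies the probability of any other event by at most $1/c$.

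By stochastic monotonicity, the law $\mathbb Q$ of $B^N$ given $B^N\ge g'_N$ has two properties for large $N$.
\begin{enumerate}
\item[(1)] Given the path up to time $y_0\le r^2/4$, with $B^N(y_0)\le3Kr$, the probability that $B^N\ge g_N$ on $[y_0,4r^2]$ is at most $1-c$.
\item[(2)] For each $\varepsilon>0$ there is $\Lambda=\Lambda(K,\delta,\varepsilon)\ge4$ such that $\mathbb Q(B^N(4r^2)>\Lambda r)\le\varepsilon$.
\end{enumerate}

Choose good scales $r_1<\dots<r_M\le1$ with $r_{i+1}\ge\Lambda r_i$. Apply (1) at the scale $r_1$ with $y_0=0$, and at the scale $r_{i+1}$ with $y_0=4r_i^2$. By (2),
\[
\limsup_N\mathbb Q(B^N\ge g_N)\le(1-c)^M+M\varepsilon .
\]
Let $\varepsilon\to0$ and then $M\to\infty$.
\end{proof}

\end{document}
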